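\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Fibonacci conformal blocks in genus four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Mb}{\overline{\mathrm{M}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
  We show that the level five $\SO(3)$ quantum representation of the
  genus four mapping class group has thin image, and that its kernel
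  is generated by fifth powers of Dehn twists. We also show that no
  braid of eight Fibonacci anyons entangles two four-anyon qubits
  without leakage. The proofs combine a Chern class computation, valid
  in every genus, with a global Torelli theorem for complex variations
  of Hodge structure of weight three.
\end{abstract}

\maketitle

\section{Introduction}

The $\SO(3)$ conformal blocks at a prime level $p\geq 5$ are
projectively flat bundles on the moduli spaces of curves. Their
monodromy representations are the quantum representations of mapping
class groups \cite{BHMV}. The kernel of such a representation contains
the $p$-th powers of all Dehn twists, and its image lies in an
arithmetic group \cite{GM}. Do these powers generate the kernel, and
does the image have finite index? See \cite[Questions 2.1 and
2.3]{Funar} and \cite{FP}. In this article we answer both questions at
level five, the Fibonacci case, for the closed surface of genus four
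and for nine surfaces with marked points.

The images are known to be Zariski dense in wide generality
\cite{FLW,LW,DGS}, and the kernels have been compared with the Johnson
filtration \cite{DS}. The work closest to ours is that of Deroin and
March\'e \cite{DM}. For five pairs $(g,n)$, all with $2g+n\leq 5$,
they prove that the Fibonacci representation is the holonomy of a
complex hyperbolic structure on a compactification of the moduli
space. In those cases the moduli space has the same dimension as the
symmetric space of the target group. In genus four these dimensions
are $9$ and $625$.

Our main result, Theorem \ref{thm:main}, concerns the ten pairs
$(g,n)$ with $2g+n=8$ or $9$. It says that the kernel is generated by
fifth powers of Dehn twists, that the image has infinite index in the
arithmetic group, and that the compactification of Deroin and March\'e
is aspherical. In particular, the genus four mapping class group
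modulo fifth powers of Dehn twists embeds as a thin subgroup of a
cocompact lattice in $\PU(25,25)$. The proof has three parts.
\begin{itemize}
\item Godfard \cite{Godfard} has shown that conformal blocks carry
  variations of Hodge structure compatible with factorisation. In the
  Fibonacci case the first Hodge bundle is a line bundle, and we prove
  that its Kodaira--Spencer map is an isomorphism whenever
  $2g+n\geq5$ (Theorem \ref{thm:ks}). For this we compute a first
  Chern class from its degrees on F-curves, as Fakhruddin \cite{Fak}
  did for the bundles of conformal blocks themselves. Related
  computations of Toledo classes appear in \cite{DM}.
\item For any such variation of weight three over a compact base, the
  last component of the Higgs field is bounded by the first
  (Proposition \ref{prop:schwarz}).
\item This bound gives a gradient estimate for a difference of two
  Hodge norms. It follows that the period map embeds the universal
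  cover (Theorem \ref{thm:torelli}).
\end{itemize}

The use of gradient flows of Hodge norms to prove thinness goes back
to Filip \cite{Filip}; see also Yu and Zhang \cite{YZ}. Their weight
three variations live on a curve, and it is the middle component of
the Higgs field that is assumed invertible. Comparison of the
components of a Higgs field on a curve by the maximum principle is a
theme of \cite{DL}. Theorem \ref{thm:torelli} may also be viewed as a
weight three analogue of the fact, used in \cite{CTT}, that complete
spacelike submanifolds of maximal dimension in a pseudo-hyperbolic
space are graphs.

We give one application to quantum computation. Braids of Fibonacci
anyons approximate every gate, but no braid has been found that
preserves the computational subspace of two qubits exactly and
entangles them; see \cite{AS,CTVWW}. We prove that for qubits encoded
in four anyons each there is no such braid (Theorem \ref{thm:leak}).

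We do not settle the two questions for $2g+n\geq 10$, where the weight
exceeds three, or at other levels.

\smallskip

In \S\ref{sec:prelim} we collect the facts we need and compute the
Hodge numbers. The Kodaira--Spencer map is treated in \S\ref{sec:ks}
and variations of weight three in \S\ref{sec:three}; these two
sections are independent. The main theorem is proved in
\S\ref{sec:main} and applied to braids in \S\ref{sec:leak}. Some
questions are listed in \S\ref{sec:questions}.

\subsection{Notation}
We work over $\C$. We write $\Mod_{g,n}$ for the pure mapping class
group of a surface of genus $g$ with $n$ marked points, $T_\gamma$ for
the Dehn twist about a curve $\gamma$, and $N$ for the subgroup
generated by all the $T_\gamma^5$. We put
\[
\Gamma_{g,n}=\Mod_{g,n}/N,\qquad d=3g-3+n,\qquad m=2g-2+n .
\]
The dual graph of a maximally degenerate stable curve has $m$
trivalent vertices, $d$ edges and $n$ legs. Hermitian forms are linear
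in the first variable. Tangent spaces are holomorphic tangent spaces,
and we identify a vector $\xi$ with the real vector $\xi+\bar\xi$.

\section{Conformal blocks and Hodge structures} \label{sec:prelim}

\subsection{Variations of Hodge structure} \label{sec:vhs}

Let $M$ be a connected complex manifold of positive dimension, and let
$V$ be a finite dimensional vector space with a non-degenerate
Hermitian form $\la\,,\ra$. By a \emph{variation of weight at most
$w$} we mean a polarised complex variation of Hodge structure
\cite[\S8]{Simpson} on the constant bundle, indexed as follows. There
is a smooth orthogonal decomposition
\[
M\times V=E_0\oplus\dots\oplus E_w
\]
such that $(-1)^j\la\,,\ra$ is positive definite on $E_j$. The sum of
these definite forms is the Hodge metric $(\,,)$, with norm
$|\cdot|$. The trivial connection has the form $D+\theta+\theta^*$,
where $D$ is unitary and preserves each $E_j$, and $\theta$ is a
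$(1,0)$-form with $\theta(\xi)E_j\subset E_{j+1}$. No real structure
is assumed.

We use the following standard consequences of flatness. The connection
$D$ makes each $E_j$ a holomorphic bundle, $\theta$ is holomorphic,
and
\begin{equation} \label{eq:commute}
\theta(\xi)\theta(\eta)=\theta(\eta)\theta(\xi).
\end{equation}
The bundle $E_0$ is a holomorphic subbundle of $M\times V$. Finally,
let $\sigma(t)$ be a holomorphic section of $E_j$ along a holomorphic
disc with tangent vector $\xi$ at $t=0$. If $|\sigma|=1$ and
$D\sigma=0$ at $t=0$, then at that point
\begin{equation} \label{eq:curv}
\partial_t\partial_{\bar t}\log|\sigma|^2
=|\theta(\xi)^*\sigma|^2-|\theta(\xi)\sigma|^2 .
\end{equation}
For a section of $E_j^*$ with value $(\cdot,\sigma)$ and vanishing
covariant derivative at $t=0$, the same formula holds with the
opposite sign.

The \emph{Kodaira--Spencer map} is the map
$\kappa:TM\to\Hom(E_0,E_1)$ induced by $\theta$. We say that the
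variation is \emph{of Calabi--Yau type} if $E_0$ has rank one and
$\kappa$ is an isomorphism. It is \emph{cocompact} if we are given a
group $\Gamma$ acting holomorphically and cocompactly on $M$, and a
homomorphism $\rho:\Gamma\to\PU(V)$, with
$\rho(\gamma)E_j(x)=E_j(\gamma x)$ for all $\gamma$, $j$ and $x$.

\subsection{The moduli spaces} \label{sec:moduli}

Let $X=X_{g,n}$ be the compact orbifold obtained from $\Mb_{g,n}$ by
replacing the smoothing parameter $q_e$ of each node $e$ by a fifth
root $u_e$. The Dehn twist about the vanishing cycle of $e$ multiplies
$u_e$ by a primitive fifth root of unity and fixes the other
coordinates. The orbifold fundamental group of $X$ is $\Gamma_{g,n}$,
and the universal cover is the quotient of the augmented Teichm\"uller
space by $N$ \cite{EF}, \cite[\S2]{DM}.

Suppose that $2g+n\geq5$. Let $\Delta\subset X$ be the reduced divisor
of curves with an unmarked elliptic tail; it is empty if $g=0$. Deroin
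and March\'e \cite[\S2]{DM} construct a contraction
\[
\pi:X_{g,n}\to Y_{g,n}
\]
onto a compact complex orbifold. It forgets the moduli of the elliptic
tails, is an isomorphism outside $\Delta$, maps $\Delta$ to a locus of
codimension two, and induces an isomorphism of orbifold fundamental
groups. In charts, each elliptic tail gives a family of rational
curves with normal degree $-1$, and these are blown down.

\subsection{The Fibonacci representation}

The level five $\SO(3)$ theory has two colours, $0$ and $\tau$. We
colour all the marked points by $\tau$ and obtain a projective
representation $\rho_{g,n}$ of $\Gamma_{g,n}$ over $\Q(\zeta_5)$. At
one complex place of this field it is unitary. Unless stated otherwise
we work at the other place. There $\rho_{0,4}$ is the holonomy of the
hyperbolic structure on $X_{0,4}$ \cite{DM}, so it is not unitary.

The representation preserves a Hermitian form and a lattice over
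$\Z[\zeta_5]$ \cite{GM}; see also \cite[\S2]{DGS}. Its image therefore
lies in an arithmetic group $\Lambda_{g,n}$, which is a cocompact
lattice in the projective unitary group of the form at our chosen
place.

A colouring of the edges of a trivalent graph, with legs coloured
$\tau$, is \emph{admissible} if no vertex has exactly one half-edge
coloured $\tau$. By factorisation, the fibre of the bundle of
conformal blocks at a maximally degenerate curve is a sum of lines
indexed by the admissible colourings of the dual graph. The Dehn twist
associated to an edge acts by one scalar on the colourings in which
that edge is coloured $0$, and by a different scalar on the others.
The ratio of these scalars does not depend on the edge.

The following is a special case of the main theorem of \cite{Godfard}.

\begin{thm}[Godfard] \label{thm:godfard}
  The flat bundles of conformal blocks, for all genera and all colours
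  of the marked points, carry polarisable complex variations of Hodge
  structure, with Hodge degrees in $\Q$, for which the factorisation,
  vacuum and permutation isomorphisms are isomorphisms of variations.
\end{thm}

These flat bundles are defined on finite gerbes over the $X_{g,n}$,
whose structure groups act by scalars. So their Hodge bundles have
well defined rational degrees on curves in $X$, and the bundles of
homomorphisms between Hodge bundles descend to $X$. On the universal
cover of $X$ we get a variation which is equivariant for the
projective representation.

\begin{lem} \label{lem:hodge}
  For one of the two embeddings defining our place, the variation
  attached to $\rho_{g,n}$ has weight at most $\lfloor m/2\rfloor$. At
  a maximally degenerate curve, $E_j$ is spanned by the admissible
  colourings in which exactly $2j$ vertices meet an edge coloured $0$.
  The bundle $E_0$ has rank one, and if $m\geq3$ then $E_1$ has rank
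  $d$.
\end{lem}

\begin{proof}
  We shift the Hodge degrees so that the two-point blocks on the
  sphere have degree zero. By the vacuum isomorphisms, so do the
  three-point blocks with colours $(0,0,0)$ and $(0,\tau,\tau)$. Let
  $\delta$ be the Hodge degree of the block with colours
  $(\tau,\tau,\tau)$. A colouring with $k$ vertices of this last type
  has Hodge degree $k\delta$.

  For $(g,n)=(0,4)$ the Hodge degrees are $0$ and $2\delta$. If
  $2\delta\neq\pm1$, then $\theta=0$ and $\rho_{0,4}$ would be
  unitary. So $\delta=\pm1/2$. Complex conjugation changes the sign,
  and we choose the embedding for which $\delta=1/2$. Counting
  half-edges coloured $\tau$ shows that $k\equiv n\equiv m \pmod 2$.
  We let $E_j$ be the part of Hodge degree $m/2-j$.

  It remains to find the rank of $E_1$. The edges coloured $0$ form a
  subgraph whose vertices have valence one or three. If it has two
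  vertices and is not the whole graph, then it is either a single edge
  which is not a loop, or a loop together with the adjacent edge. So
  these colourings correspond bijectively to the $d$ edges.
\end{proof}

We use this embedding from now on. Colourings weighted by $z^k$ are
counted by the Frobenius algebra with orthonormal basis $1,\tau$ and
relation $\tau^2=1+z\tau$. Hence
\[
\sum_j (\operatorname{rank}E_j)\,z^{m-2j}
=\sum_{\mu^2=1+z\mu}\mu^n(1+\mu^2)^{g-1}.
\]
For $2g+n=8$ and $9$ the ranks of $E_0,\dots,E_3$ are as follows.
\begin{equation} \label{eq:table}
\begin{array}{c|l@{\qquad\qquad}c|l}
(0,8) & 1,\ 5,\ 6,\ 1   & (0,9) & 1,\ 6,\ 10,\ 4\\
(1,6) & 1,\ 6,\ 9,\ 2   & (1,7) & 1,\ 7,\ 14,\ 7\\
(2,4) & 1,\ 7,\ 13,\ 4  & (2,5) & 1,\ 8,\ 19,\ 12\\
(3,2) & 1,\ 8,\ 18,\ 8  & (3,3) & 1,\ 9,\ 25,\ 20\\
(4,0) & 1,\ 9,\ 24,\ 16 & (4,1) & 1,\ 10,\ 32,\ 32
\end{array}
\end{equation}

\begin{rem} \label{rem:torus}
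  On $X_{1,1}$ the block with colour $\tau$ has rank one. The block
  with colour $0$ has rank two, and neither of its colourings has a
  vertex of type $(\tau,\tau,\tau)$. So each of these blocks has a
  single Hodge degree. By factorisation, the decomposition
  $\bigoplus E_j$ is parallel along any family in which only elliptic
  tails vary.
\end{rem}

\section{The Kodaira--Spencer map} \label{sec:ks}

\subsection{The case $g=0$, $n=4$}

The orbifold $X_{0,4}$ is a sphere with three points of order five. We
give an ordinary point degree one, so that $\deg TX_{0,4}=-2/5$.

\begin{lem} \label{lem:04}
  On $X_{0,4}$ the map $\kappa$ is an isomorphism, and
  $\deg E_0=1/5$, $\deg E_1=-1/5$.
\end{lem}

\begin{proof}
  Since $\theta\neq0$, the curvature formula \eqref{eq:curv} shows
  that $k=\deg E_0-\deg E_1$ is positive. The divisor of zeros of
  $\kappa$ has degree $2/5-k<2/5$. So $\kappa$ has no zero at an
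  ordinary point, and its orders of vanishing in the charts at the
  three boundary points have sum at most one.

  At each boundary point $E_0$ and $E_1$ are the summands coloured
  $\tau$ and $0$. The Dehn twist therefore acts on $\Hom(E_0,E_1)$ by
  the same scalar at all three points. As $\kappa$ is invariant, the
  three orders are congruent modulo $5$, so they are all zero. Thus
  $k=2/5$, while $\deg E_0+\deg E_1=0$ by flatness.
\end{proof}

\subsection{Degrees on F-curves}

For the rest of this section we assume that $2g+n\geq5$. By Lemma
\ref{lem:hodge}, $\det\kappa$ is a section of the orbifold line bundle
\[
L=\det\Hom(E_0,E_1)\otimes(\det TX)^{-1}
\]
on $X$. An F-curve is the closure of a one dimensional stratum of
$\Mb_{g,n}$. Its moving component is parametrised by $\Mb_{0,4}$ or by
$\Mb_{1,1}$. The F-curves span the rational one-cycles modulo
numerical equivalence; see \cite{GKM} and \cite[\S2.2]{Fak}.

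\begin{prop} \label{prop:c1}
  The line bundle $L$ is numerically equivalent to $\Delta$.
\end{prop}

\begin{proof}
  We compare degrees on an F-curve $C$, pulling back by the gluing map
  that parametrises it. Let $G$ be the dual graph of its general
  member and $w$ the vertex of the moving component. The normal bundle
  of the gluing map is a sum of line bundles $N_e$, one for each of
  the $d-1$ edges of $G$. Here $N_e^{\otimes5}$ is the product of the
  tangent lines to the two branches at the node $e$.

  Suppose first that $w$ has genus zero and valence four. Then
  $\deg N_e=-k_e/5$, where $k_e$ is the number of ends of $e$ at $w$.
  Hence
  \[
  \deg TX|_C=-\frac25-\sum_e\frac{k_e}5 .
  \]
  By factorisation, the variation on $C$ is a sum over the colourings
  of $G$ of four-point blocks tensored with flat line bundles. A
  four-point block has rank at most one, and so has degree zero,
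  unless all four colours are $\tau$. By Lemma \ref{lem:04}, the
  colouring which is $\tau$ everywhere contributes $E_0$, of degree
  $1/5$, and a summand of $E_1$ of degree $-1/5$.

  For an edge $e$ let $c_e$ be the following colouring. We colour $e$
  by $0$. If $e$ is a loop at a trivalent vertex, we also colour the
  adjacent edge by $0$. All other edges are coloured $\tau$. Each
  $c_e$ contributes a line bundle $L_e$ to $E_1$, and since $E_1$ has
  rank $d$ there are no further contributions. The degree of $L_e$ is
  $1/5$ if $c_e$ has colour $\tau$ on the four half-edges at $w$, and
  is $0$ otherwise. Therefore
  \[
  \deg\Hom(E_0,L_e)-\deg N_e=
  \begin{cases}
    1/5 & \text{if $e$ is a loop at $w$,}\\
    -1/5 & \text{if $e$ is a loop at another vertex joined to $w$,}\\
    0 & \text{otherwise.}
  \end{cases}
  \]
  If there are $\alpha$ loops of the first kind and $\beta$ of the
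  second, we get $\deg L|_C=(\alpha-\beta)/5$.

  On the other hand, $5\Delta$ is the pullback of the elliptic tail
  divisor of the stack $\Mb_{g,n}$. A loop of the first kind gives one
  point of $\Mb_{0,4}$ at which a new elliptic tail appears, and so
  contributes $1$ to $5\Delta\cdot C$. A loop of the second kind is a
  fixed elliptic tail attached to the moving component, and
  contributes $-1$. Elliptic tails attached elsewhere contribute $0$.
  So $\Delta\cdot C=(\alpha-\beta)/5$ as well.

  Now suppose that $w$ has genus one and valence one, and let $b$ be
  the edge at $w$. We use degrees on the stack $\Mb_{1,1}$, where the
  cotangent line has degree $1/24$. Then $\deg N_b=-1/120$, and the
  other $N_e$ have degree zero. The degree of $TX_{1,1}$ is its
  orbifold Euler characteristic, $-1/12+1/10=1/60$. Thus
  $\deg TX|_C=1/120$. By Remark \ref{rem:torus}, $\Hom(E_0,E_1)$ is
  flat on $C$. Hence
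  \[
  \deg L|_C=-1/120=\deg N_b=\Delta\cdot C . \qedhere
  \]
\end{proof}

\subsection{The contracted moduli space}

\begin{thm} \label{thm:ks}
  Let $2g+n\geq5$. The universal cover $M$ of $Y_{g,n}$ is a manifold,
  on which $\Gamma_{g,n}$ acts faithfully, properly and cocompactly.
  The Fibonacci conformal blocks define a $\rho_{g,n}$-equivariant
  variation of Calabi--Yau type on $M$, of weight at most
  $\lfloor m/2\rfloor$.
\end{thm}

\begin{proof}
  Choose a maximally degenerate curve whose dual graph has no loops.
  (For $g\leq1$ take a tree or a cycle with legs. For $g\geq2$ take a
  loopless trivalent graph of genus $g$ and attach the legs along an
  edge.) At this point of $X$, each vector $\partial/\partial u_e$ is
  tangent to an F-curve of type $\Mb_{0,4}$. Its image under $\kappa$
  is non-zero by Lemma \ref{lem:04}. These $d$ vectors transform by
  distinct characters of the group $(\Z/5)^d$ generated by the Dehn
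  twists, so their images are linearly independent. Thus $\det\kappa$
  is not identically zero.

  Let $Z$ be its divisor. By Proposition \ref{prop:c1}, $Z$ is
  numerically equivalent to $\Delta$. The divisor $\Delta$ is covered
  by curves along which a single elliptic tail varies. These have
  negative intersection with $\Delta$, hence with $Z$, so they lie in
  $Z$. Therefore $Z-\Delta$ is effective and numerically trivial. The
  coarse space of $X$ is projective, so $Z=\Delta$.

  By Remark \ref{rem:torus}, in charts the period map is constant on
  the fibres of $\pi$. It therefore descends to a holomorphic map on
  the charts of $Y_{g,n}$, which is horizontal by continuity. The
  Kodaira--Spencer map of the resulting variation is an isomorphism
  outside $\pi(\Delta)$. This locus has codimension two, so the map is
  an isomorphism everywhere.

  The general curve of type $(g,n)$ has no non-trivial automorphism.
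  Hence each local group of $Y_{g,n}$ acts faithfully on the tangent
  space of its chart, and so on $\Hom(E_0,E_1)$. The latter action
  factors through $\rho_{g,n}$. Thus the local groups inject into
  $\Gamma_{g,n}$, and $M$ is a manifold. The assertions about the
  action follow, since $Y_{g,n}$ is compact and has trivial generic
  stabiliser.
\end{proof}

\begin{rem}
  For $2g+n=5$ the weight is one, and we recover the complex
  hyperbolic structures found in \cite{DM} in these cases.
\end{rem}

\section{Variations of weight three} \label{sec:three}

In this section we fix a cocompact variation of Calabi--Yau type and
of weight at most three on a manifold $M$, as in \S\ref{sec:vhs}. We
give $M$ the Hermitian metric
\[
|\xi|=|\theta(\xi)e|,\qquad e\in E_0,\ |e|=1 .
\]
It is invariant under $\Gamma$, and hence complete.

\subsection{A Schwarz lemma}

\begin{prop} \label{prop:schwarz}
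  For all $x\in M$, $\xi\in T_xM$ and $a\in E_2(x)$ we have
  $|\theta(\xi)a|\leq|\xi|\,|a|$.
\end{prop}

\begin{proof}
  Let $\lambda$ be the supremum of $|(\theta(\xi)a,b)|$ over all $x$
  and all unit vectors $\xi\in T_xM$, $a\in E_2(x)$, $b\in E_3(x)$. We
  may assume that $\lambda>0$. By cocompactness the supremum is
  attained, and we fix $x,\xi,a,b$ with $(\theta(\xi)a,b)=\lambda$.
  Write $A=\theta(\xi)$. Then
  \[
  Aa=\lambda b,\qquad A^*b=\lambda a .
  \]
  Choose a unit vector $e\in E_0(x)$ and put $f=Ae$ and $c=Af$. Then
  $|f|=1$, and $A^*f=e$ because $E_0$ has rank one.

  We first claim that
  \begin{equation} \label{eq:middle}
  |A^*a|\leq|c| .
  \end{equation}
  Indeed, any unit vector $u\in E_1(x)$ has the form $\theta(\eta)e$
  with $|\eta|=1$. By \eqref{eq:commute},
  \[
  \lambda\,(u,A^*a)=(Au,A^*b)=(A^2\theta(\eta)e,b)=(\theta(\eta)c,b).
  \]
  By the definition of $\lambda$, the last term has modulus at most
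  $\lambda|c|$. This proves \eqref{eq:middle}.

  Next, extend $e$, $a$ and $\beta=(\cdot,b)$ to local holomorphic
  sections of $E_0$, $E_2$ and $E_3^*$ whose covariant derivatives
  vanish at $x$. In local coordinates consider a disc
  $x(t)=x+t\xi+t^2\eta$, and put $f(t)=\theta(x'(t))e$. This is a
  holomorphic section of $E_1$ along the disc. Its covariant
  derivative at $t=0$ is the sum of $2\theta(\eta)e$ and a term
  independent of $\eta$. Since $\kappa$ is surjective, we can choose
  $\eta$ so that this derivative vanishes.

  The function $h(t)=\beta(\theta(x'(t))a)$ is holomorphic, and
  $h(0)=\lambda$. As $|x'(t)|=|f|/|e|$, the function
  \[
  \phi=\log|h|^2-\log|\beta|^2-\log|a|^2-\log|f|^2+\log|e|^2
  \]
  is at most $\log\lambda^2$, with equality at $t=0$. We apply
  \eqref{eq:curv} to the last four terms, noting that $Ab=0$ and
  $A^*e=0$. This gives
  \[
  0\geq\partial_t\partial_{\bar t}\phi(0)
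  =\lambda^2+(\lambda^2-|A^*a|^2)+(|c|^2-1)-1 .
  \]
  By \eqref{eq:middle} the right hand side is at least
  $2\lambda^2-2$. So $\lambda\leq1$.
\end{proof}

\subsection{The Torelli theorem}

\begin{thm} \label{thm:torelli}
  For a cocompact variation of Calabi--Yau type and of weight at most
  three, the following hold.
  \begin{enumerate}
  \item If $u\in E_0(x)$ and $v\in E_0(y)$ are unit vectors, then
    \[
    |\la u,v\ra|\geq\cosh\dist(x,y).
    \]
  \item The manifold $M$ is contractible and non-compact.
  \item The fixed locus in $M$ of any element of $\Gamma$ is connected
    or empty.
  \end{enumerate}
\end{thm}

\begin{proof}
  Fix $y$ and $v$. At a variable point of $M$ write
  $v=v_0+v_1+v_2+v_3$ with $v_j\in E_j$, and put $a_j=|v_j|$. Since
  $\la v,v\ra=1$, we have $a_0^2-a_1^2+a_2^2-a_3^2=1$. We study the
  smooth function
  \[
  Q=a_0^2-a_3^2-1=a_1^2-a_2^2 .
  \]
  As $v$ is constant, the covariant derivative of $v_j$ in the real
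  direction $\xi$ is
  \begin{equation} \label{eq:flat}
  -\theta(\xi)v_{j-1}-\theta(\xi)^*v_{j+1}.
  \end{equation}

  At $y$ we have $v_1=v_2=v_3=0$. There the derivative of $v_1$ is
  $-\theta(\xi)v$, of norm $|\xi|$, and the derivative of $v_2$ is
  zero. By the second expression for $Q$, it follows that $Q(y)=0$ and
  that $y$ is a non-degenerate local minimum.

  At any point, the first expression for $Q$ and \eqref{eq:flat} give
  \[
  dQ(\xi)=-2\operatorname{Re}(\theta(\xi)v_0,v_1)
  +2\operatorname{Re}(\theta(\xi)v_2,v_3).
  \]
  Consider a point at which $Q>0$. Then $a_0>a_3$ and $a_1>a_2$. Since
  $\kappa$ is an isomorphism, there is a unit vector $\xi$ with
  $\theta(\xi)v_0=-(a_0/a_1)v_1$. For this $\xi$, Proposition
  \ref{prop:schwarz} gives
  \[
  dQ(\xi)\geq2(a_0a_1-a_2a_3)>0 .
  \]
  Moreover,
  \[
  (a_0a_1-a_2a_3)^2=(a_0^2-a_3^2)(a_1^2-a_2^2)+(a_0a_2-a_1a_3)^2
  \geq(Q+1)Q .
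  \]
  On the set $\{Q\geq0\}$ define $r\geq0$ by $\sinh^2r=Q$. We have
  shown that
  \begin{equation} \label{eq:grad}
  |\nabla r|\geq1\quad\text{wherever } Q>0 .
  \end{equation}

  We now prove that $Q>0$ on all of $M\setminus\{y\}$. By the Morse
  lemma, for small $\epsilon>0$ there is a closed ball $B$ around $y$
  such that $r=\epsilon$ on $S=\partial B$ and $0<r<\epsilon$ at the
  interior points other than $y$. On $\{Q>0\}$ consider the vector
  field $\nabla r/|\nabla r|^2$. By \eqref{eq:grad} it has length at
  most one, and $r$ increases at unit rate along its flow $\Phi_t$. A
  trajectory starting on $S$ stays in the closed set
  $\{Q\geq\sinh^2\epsilon\}$. Since $M$ is complete, it is defined for
  all $t\geq0$. Put
  \[
  M'=B\cup\bigcup_{t\geq0}\Phi_t(S).
  \]
  This set is open, because the flow is transverse to $S$. It is also
  closed. Indeed, suppose that $\Phi_{t_k}(s_k)$ converges in $M$,
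  with $s_k\in S$. Then $Q$ is bounded along the sequence, so the
  $t_k$ are bounded, and a subsequence of $(s_k,t_k)$ converges. Hence
  $M'=M$.

  It follows that $r$ is a proper, unbounded function on $M$ which
  vanishes only at $y$. The backward flow retracts $M$ onto $B$, which
  proves (2). For $x\notin B$ it also gives
  $\dist(x,y)\leq r(x)-\epsilon+\operatorname{diam}B$. Letting
  $\epsilon\to0$ we get $\dist(x,y)\leq r(x)$. Since
  \[
  |\la u,v\ra|^2=a_0(x)^2\geq1+Q(x)=\cosh^2r(x),
  \]
  this proves (1).

  Finally, suppose that $\gamma\in\Gamma$ has a fixed point, and take
  this point as $y$. Then $\gamma$ preserves $Q$ and the metric, so it
  commutes with the flow. The backward trajectory of any other fixed
  point consists of fixed points and converges to $y$. This proves (3).
\end{proof}

\begin{cor} \label{cor:thin}
  The map $M\to\bP(V)$, $x\mapsto E_0(x)$, is a proper holomorphic
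  embedding into the open set of positive lines. The kernel of $\rho$
  acts trivially on $M$. If $E_2\neq0$, then $\rho(\Gamma)$ is not a
  lattice in $\PU(V)$.
\end{cor}

\begin{proof}
  The map is an immersion because $\kappa$ is injective. It is
  injective and proper by Theorem \ref{thm:torelli}(1). The second
  assertion follows by equivariance.

  Let $F$ be the set of isotropic lines in the closure of the image of
  $M$. It is closed and invariant under $\rho(\Gamma)$, and it is
  non-empty because $M$ is non-compact. The isotropic lines form the
  quotient of $\PU(V)$ by a parabolic subgroup, and every orbit of a
  lattice on such a quotient is dense \cite[Lemma 8.5]{Mostow}. So it
  suffices to find an isotropic line outside $F$.

  Fix $y\in M$ and unit vectors $e_1\in E_1(y)$, $e_2\in E_2(y)$. The
  vector $u=e_1+e_2$ is isotropic. Suppose that $u=\lim u_k$ with
  $0\neq u_k\in E_0(y_k)$. Let $s$ be a nowhere vanishing holomorphic
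  section of $E_0$ on a connected neighbourhood of $y$. By Theorem
  \ref{thm:torelli}(1), the holomorphic functions $\la s,u_k\ra$ have
  no zeros. By Hurwitz's theorem their limit $\la s,u\ra$ vanishes
  either nowhere or everywhere. But it vanishes at $y$, and its
  differential there is $\xi\mapsto\la\theta(\xi)s(y),e_1\ra$, which
  is not zero. This is a contradiction.
\end{proof}

\section{The case $2g+n=8$ or $9$} \label{sec:main}

\begin{thm} \label{thm:main}
  Suppose that $2g+n=8$ or $9$.
  \begin{enumerate}
  \item The kernel of the Fibonacci representation of $\Mod_{g,n}$ is
    generated by the fifth powers of Dehn twists.
  \item Its image has infinite index in $\Lambda_{g,n}$.
  \item The universal cover of $Y_{g,n}$ is a contractible manifold.
  \end{enumerate}
\end{thm}

\begin{proof}
  Here $m=6$ or $7$. Theorem \ref{thm:ks} therefore gives a cocompact
  variation of Calabi--Yau type and of weight at most three on the
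  universal cover $M$ of $Y_{g,n}$. Theorem \ref{thm:torelli} gives
  (3). Since $\Gamma_{g,n}$ acts faithfully on $M$, Corollary
  \ref{cor:thin} gives (1). The image is infinite, because $M$ is
  non-compact.

  Suppose that the image has finite index in $\Lambda_{g,n}$. By the
  Borel density theorem it acts irreducibly on $V$. So the
  polarisation is proportional to the Hermitian form that defines
  $\Lambda_{g,n}$, and the image is a lattice in $\PU(V)$. As
  $E_2\neq0$ by \eqref{eq:table}, this contradicts Corollary
  \ref{cor:thin}.
\end{proof}

Assertions (1) and (2) are invariant under Galois conjugation, so they
hold at the unitary place too. Recall that a subgroup of an arithmetic
group is \emph{thin} if it is Zariski dense and has infinite index.

\begin{cor}
  The group $\Gamma_{4,0}$ is isomorphic to a thin subgroup of a
  cocompact arithmetic lattice in $\PU(25,25)$. It is residually
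  finite, and it has a subgroup of finite index which is the
  fundamental group of a compact aspherical complex manifold of
  dimension nine.
\end{cor}

\begin{proof}
  The signature is read off from \eqref{eq:table}, and density is a
  theorem of Larsen and Wang \cite{LW}. A finitely generated linear
  group over $\C$ is residually finite and virtually torsion free, and
  a torsion free subgroup of $\Gamma_{4,0}$ acts freely on $M$.
\end{proof}

\begin{rem}
  The images in Theorem \ref{thm:main} are likewise thin for $g=0$ and
  for $g\geq3$, by the density theorems of \cite{FLW} and \cite{DGS}.
  The proof of the theorem does not use $E_3\neq0$. It therefore
  applies also when $2g+n=6$ or $7$, where Proposition
  \ref{prop:schwarz} is vacuous.
\end{rem}

\section{The case $g=0$, $n=8$: leakage} \label{sec:leak}

In this section we use the unitary place. The state space $V$ of eight
Fibonacci anyons of trivial total charge is the space of conformal
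blocks for $(g,n)=(0,8)$, of dimension $13$. The braid group $B_8$
acts on $\bP(V)$ through the full mapping class group of the sphere
with eight marked points. This action extends $\rho_{0,8}$, and we
denote it by $\rho$.

A qubit is the two dimensional state space $H$ of four anyons of
trivial total charge. Let $\gamma$ be the round curve enclosing the
first four points. Factorisation along $\gamma$ gives
$V=W\oplus W^\perp$, where the summand coloured $0$ is the
computational subspace $W=H\otimes H$. A braid is \emph{leakage-free}
if it preserves $W$.

\begin{thm} \label{thm:leak}
  Up to a phase, a leakage-free braid in $B_8$ acts on $H\otimes H$
  either as $A_1\otimes A_2$, or as $A_1\otimes A_2$ followed by the
  exchange of the two factors. Here $A_1$ and $A_2$ lie in the image
  of $B_4$. In particular, no leakage-free braid is entangling.
\end{thm}

\begin{proof}
  Let $\sigma$ be the mapping class of a leakage-free braid. By
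  unitarity $\rho(\sigma)$ preserves both eigenspaces $W$ and
  $W^\perp$ of $\rho(T_\gamma)$. Hence
  $\rho(T_{\sigma\gamma})=\rho(T_\gamma)$. By Theorem
  \ref{thm:main}(1), $T_{\sigma\gamma}$ and $T_\gamma$ define the same
  element $T$ of $\Gamma_{0,8}$.

  In genus zero $Y_{0,8}=X_{0,8}$, so $M$ is the augmented
  Teichm\"uller space modulo $N$. Let $D_\gamma\subset M$ be the image
  of the locus where $\gamma$ is pinched. It is a connected component
  of the preimage of a smooth boundary divisor, and so is a closed
  complex hypersurface in $M$. The same holds for $D_{\sigma\gamma}$.

  The element $T$ has order five and fixes both hypersurfaces
  pointwise. Its fixed locus is a proper complex submanifold of $M$,
  and it is connected by Theorem \ref{thm:torelli}(3). It therefore
  equals both $D_\gamma$ and $D_{\sigma\gamma}$. Looking at a point
  where just one curve is pinched, we see that
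  $\sigma\gamma=\nu\gamma$ for some $\nu\in N$.

  Since $\rho(\nu)=1$, we may replace $\sigma$ by $\nu^{-1}\sigma$ and
  assume that it fixes $\gamma$. The stabiliser of $\gamma$ is
  generated by the image of $B_4\times B_4$ and by the braid which
  passes the first four strands together over the last four. The
  former acts on the two factors of $H\otimes H$ separately. The
  latter exchanges them, by naturality of the braiding.
\end{proof}

\section{Questions} \label{sec:questions}

\begin{ques}
  Does Theorem \ref{thm:main} hold for all $(g,n)$ with
  $2g+n\geq10$?
\end{ques}

Theorem \ref{thm:ks} applies in this range, but the function $Q$ of
\S\ref{sec:three} is no longer suitable. For the tensor product of
four copies of the uniformising variation on the disc, at distance $t$
from the origin in each factor, one has
$a_2^2/a_1^2=\frac32\tanh^2t$. So already in weight four
$a_1^2-a_2^2$ can be negative.

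\begin{ques}
  Is $\la u,v\ra\neq0$ for all non-zero $u\in E_0(x)$ and
  $v\in E_0(y)$, for the Fibonacci variation in every genus $g\geq5$?
\end{ques}

By the argument of Corollary \ref{cor:thin}, a positive answer would
show that the image is thin.

\begin{ques}
  Is there an analogue of Theorem \ref{thm:ks} for a suitable Galois
  conjugate of the $\SO(3)$ conformal blocks at every odd level
  greater than five?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AS}
{\sc R.~Ainsworth and J.~K. Slingerland}, {\em Topological qubit
design and leakage}, New J. Phys., 13 (2011), 065030.

\bibitem{BHMV}
{\sc C.~Blanchet, N.~Habegger, G.~Masbaum, and P.~Vogel}, {\em
Topological quantum field theories derived from the Kauffman bracket},
Topology, 34 (1995), pp.~883--927.

\bibitem{CTT}
{\sc B.~Collier, N.~Tholozan, and J.~Toulisse}, {\em The geometry of
maximal representations of surface groups into $\mathrm{SO}_0(2,n)$},
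Duke Math. J., 168 (2019), pp.~2873--2949.

\bibitem{CTVWW}
{\sc S.~X. Cui, K.~T. Tian, J.~F. Vasquez, Z.~Wang, and H.~M. Wong},
{\em The search for leakage-free entangling Fibonacci braiding gates}.
\newblock arXiv:1904.01731.

\bibitem{DL}
{\sc S.~Dai and Q.~Li}, {\em On cyclic Higgs bundles}, Math. Ann., 376
(2020), pp.~1225--1260.

\bibitem{DM}
{\sc B.~Deroin and J.~March\'e}, {\em Toledo invariants of topological
quantum field theories}.
\newblock arXiv:2207.09952.

\bibitem{DGS}
{\sc R.~Detcherry, P.~Godfard, and R.~Santharoubane}, {\em On the
density and surjectivity of $\mathrm{SO}(3)$-Witten--Reshetikhin--Turaev
quantum representations}.
\newblock arXiv:2607.09633.

\bibitem{DS}
{\sc R.~Detcherry and R.~Santharoubane}, {\em On the kernel of
$\mathrm{SO}(3)$-Witten--Reshetikhin--Turaev quantum representations}.
\newblock arXiv:2309.11906.

\bibitem{EF}
{\sc P.~Eyssidieux and L.~Funar}, {\em Orbifold K\"ahler groups
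related to mapping class groups}.
\newblock Preprint, 2021.

\bibitem{Fak}
{\sc N.~Fakhruddin}, {\em Chern classes of conformal blocks}, in
Compact moduli spaces and vector bundles, vol.~564 of Contemp. Math.,
Amer. Math. Soc., 2012, pp.~145--176.

\bibitem{Filip}
{\sc S.~Filip}, {\em Uniformization of some weight 3 variations of
Hodge structure, Anosov representations, and Lyapunov exponents}.
\newblock arXiv:2110.07533.

\bibitem{FLW}
{\sc M.~H. Freedman, M.~J. Larsen, and Z.~Wang}, {\em The
two-eigenvalue problem and density of Jones representation of braid
groups}, Comm. Math. Phys., 228 (2002), pp.~177--199.

\bibitem{Funar}
{\sc L.~Funar}, {\em On mapping class group quotients by powers of
Dehn twists and their representations}.
\newblock arXiv:2009.05961.

\bibitem{FP}
{\sc L.~Funar and W.~Pitsch}, {\em Images of quantum representations
of mapping class groups and Dupont--Guichardet--Wigner
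quasi-homomorphisms}.
\newblock arXiv:1209.0302.

\bibitem{GKM}
{\sc A.~Gibney, S.~Keel, and I.~Morrison}, {\em Towards the ample cone
of $\overline{M}_{g,n}$}, J. Amer. Math. Soc., 15 (2002),
pp.~273--294.

\bibitem{GM}
{\sc P.~M. Gilmer and G.~Masbaum}, {\em Integral lattices in TQFT},
Ann. Sci. \'Ecole Norm. Sup. (4), 40 (2007), pp.~815--844.

\bibitem{Godfard}
{\sc P.~Godfard}, {\em Hodge structures on conformal blocks}.
\newblock arXiv:2406.07459.

\bibitem{LW}
{\sc M.~Larsen and Z.~Wang}, {\em Density of the $\mathrm{SO}(3)$ TQFT
representation of mapping class groups}, Comm. Math. Phys., 260
(2005), pp.~641--658.

\bibitem{Mostow}
{\sc G.~D. Mostow}, {\em Strong rigidity of locally symmetric spaces},
vol.~78 of Ann. of Math. Studies, Princeton University Press, 1973.

\bibitem{Simpson}
{\sc C.~T. Simpson}, {\em Constructing variations of Hodge structure
using Yang--Mills theory and applications to uniformization}, J. Amer.
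Math. Soc., 1 (1988), pp.~867--918.

\bibitem{YZ}
{\sc F.~Yu and J.~Zhang}, {\em Lyapunov spectrum, Harder--Narasimhan
filtration and thin monodromy}.
\newblock arXiv:2611.06388.

\end{thebibliography}

\end{document}
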